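\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{fact}[theorem]{Fact}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}

\title{1-Factorizations of Kneser Graphs and Pseudorandom Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A 1-factorization of a graph is a partition of its edges into perfect matchings. We prove two results on their existence.
\begin{enumerate}
\item With finitely many exceptions, every Kneser graph $K(n,k)$ with $n\ge 2k+1$ and an even number of vertices has a 1-factorization. The case $n=2k+1$ settles, for all large $k$, a conjecture from the 1970s on the chromatic index of the odd graphs.
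\item An $(N,d,\lambda)$-graph with $N$ even and $d$ large has a 1-factorization if $d-\lambda\ge\sqrt{\kappa}\,(\log d)^8$, where $\kappa\le d$ is the maximum codegree. Ferber and Jain obtained this conclusion for $\lambda<d^{1-\varepsilon}$. It follows that all but finitely many connected strongly regular graphs of even order have a 1-factorization, as predicted by a conjecture of Cioab\u{a}, Guo and Haemers.
\end{enumerate}
Both proofs cut the graph into a few random bipartite pieces and make each piece exactly regular, by studying a minimal set that violates a Hall-type condition.
\end{abstract}

\section{Introduction}

We begin with two scheduling puzzles.
\begin{enumerate}
\item A club has $2k+1$ players. Every two disjoint teams of $k$ players are to meet once, with the remaining player as referee. Each team has $k+1$ matches to play. Can all the matches be held in $k+1$ days, with no team playing twice on one day?
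\item The triples of a Steiner triple system hold a tournament, in which two triples meet if they share a point. Can it be arranged in rounds so that every triple plays exactly once in each round?
\end{enumerate}
Each puzzle asks whether a regular graph has a \emph{1-factorization}, that is, a partition of its edges into perfect matchings. An even number of vertices is clearly necessary.

The \emph{Kneser graph} $K(n,k)$ has the $k$-subsets of $[n]$ as its vertices, two of them being adjacent if they are disjoint. The graph of the first puzzle is the \emph{odd graph} $K(2k+1,k)$. Its order is odd exactly when $k+1$ is a power of $2$. For $k=2$ it is the Petersen graph, which has no 1-factorization. Biggs \cite{B72} posed the puzzle in 1972 for the eleven ``footballers of Croam'', and Meredith and Lloyd \cite{ML} found a schedule for them. The expected general answer is recorded by Fiorini and Wilson \cite{FW}.

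\begin{conjecture}\label{conj}
The odd graph $K(2k+1,k)$ has a 1-factorization unless $k=2$ or $k+1$ is a power of $2$.
\end{conjecture}

This would follow from the conjecture that odd graphs with $k\ge3$ split into Hamilton cycles and at most one perfect matching \cite{ML,B79}. A single Hamilton cycle was found by M\"utze, Nummenpalo and Walczak \cite{MNW}, and in all connected Kneser graphs other than the Petersen graph by Merino, M\"utze and Namrata \cite{MMN}. When the order is even, it supplies two disjoint perfect matchings. To our knowledge, a 1-factorization of $K(2k+1,k)$ was known only for a few small $k$. Our first result is the following.

\begin{theorem}\label{thm:kneser}
All but finitely many of the Kneser graphs $K(n,k)$ with $n\ge2k+1$ and $\binom nk$ even have a 1-factorization. In particular, Conjecture \ref{conj} holds for all sufficiently large $k$.
\end{theorem}

The second puzzle leads to pseudorandom graphs. An \emph{$(N,d,\lambda)$-graph} is a simple $d$-regular graph on $N$ vertices whose adjacency eigenvalues, apart from one copy of $d$, are at most $\lambda$ in absolute value. Let $N$ be even. A gap $d-\lambda\ge2$ already gives a perfect matching (see \cite{KS}), but the known conditions for a 1-factorization are much stronger. K\"uhn and Osthus \cite{KO} treat expanders whose degree is linear in $N$. For general large $d$, Ferber and Jain \cite{FJ} proved that $\lambda<d^{1-\varepsilon}$ suffices, and asked how far this can be relaxed. Their theorem applies to neither puzzle: $\lambda=d-1$ in the first, and $\lambda\sim d/3$ in the second.

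The \emph{maximum codegree} of a graph is the largest number of common neighbors of two distinct vertices.

\begin{theorem}\label{thm:pseudo}
There is a $d_0$ such that the following holds. Let $G$ be an $(N,d,\lambda)$-graph with $N$ even, $d\ge d_0$ and maximum codegree $\kappa$. If $d-\lambda\ge\sqrt\kappa\,(\log d)^8$, then $G$ has a 1-factorization.
\end{theorem}

Thus a gap of $\sqrt d\,(\log d)^8$ always suffices, and a gap of $(\log d)^8$ suffices if there is no 4-cycle. No relation between $d$ and $N$ is required.

Cioab\u{a}, Guo and Haemers \cite{CGH} conjectured that the Petersen graph is the only connected strongly regular graph of even order without a 1-factorization. They proved this for large graphs outside the families coming from Steiner 2-designs. Theorem \ref{thm:pseudo} removes that exception, and so answers the second puzzle for large systems.

\begin{corollary}\label{cor:srg}
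All but finitely many connected strongly regular graphs of even order have a 1-factorization.
\end{corollary}

One step of our method, Lemma \ref{lem:witness}(b), follows the work of Balachandran and Kush \cite{BK} on the normalized matching property. By a theorem of Kleitman \cite{Kl}, this Hall-type property of a bipartite graph is equivalent to the existence of non-negative integer edge weights with a constant positive sum at the vertices of each side. To prove the property for a random bipartite graph, Balachandran and Kush take a minimal set witnessing its failure and pass to a complement if that set is large. Minimality then forces the set to carry extra edges. We apply this argument to weights in $\{0,1\}$, some of them prescribed. The resulting subgraphs are regular and bipartite, so they have 1-factorizations by K\H{o}nig's theorem.

We also borrow some other ideas. Random balanced bipartitions, with edges inside the parts completed by edges across, are used in \cite{FJ}. Applying the local lemma to all connected sets at once follows Bilu and Linial \cite{BL}. Describing a set by a small sample follows Sapozhenko \cite{Sa}, and comparing two graphs through short paths follows Diaconis and Saloff-Coste \cite{DS}.

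Section \ref{sec:prelim} collects our tools. Section \ref{sec:engine} reduces both theorems to a statement about the cuts of a random subgraph. Theorem \ref{thm:pseudo} and Corollary \ref{cor:srg} are proved in Section \ref{sec:pseudo}, and Theorem \ref{thm:kneser} in Section \ref{sec:kneser}. Section \ref{sec:conc} lists some open questions.

\section{Preliminaries}\label{sec:prelim}

Throughout, $d$ is larger than a suitable absolute constant, $\ell=\log d$ is the natural logarithm, and implied constants are absolute. For a vertex set $U$ in a graph $F$, let $\delta_F(U)$ be the set of edges with exactly one end in $U$. For a function $u$ on the vertices, put $u(U)=\sum_{x\in U}u(x)$.

We use the following standard facts (see \cite{AS,McD}).

\begin{fact}[Chernoff, McDiarmid]
A binomial variable of mean $\mu$ is less than $\mu/2$ with probability at most $e^{-\mu/8}$. If $X$ is a function of independent variables, and changing the $i$th variable changes $X$ by at most $c_i$, then $\bP[X-\bE X\ge t]\le\exp(-2t^2/\sum c_i^2)$ for $t>0$, and likewise for the lower tail.
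\end{fact}

\begin{fact}\label{fact:conn}
In a graph of maximum degree $\Delta$, a vertex lies in at most $(e\Delta)^z$ connected sets of size $z$.
\end{fact}

Consider a finite family of events determined by independent random variables. We call it \emph{tame} if its events can be given integer weights $z\ge1$ so that, for absolute constants $c,C>0$:
\begin{itemize}
\item an event of weight $z$ has probability at most $\exp(-c\ell^2z)$ and depends on at most $d^Cz$ variables;
\item at most $d^{Cz}$ events of weight $z$ depend on any one variable.
\end{itemize}
A union of boundedly many tame families is tame.

\begin{lemma}\label{lem:lll}
With positive probability, no event of a tame family occurs.
\end{lemma}
\begin{proof}
By the Lov\'asz local lemma \cite{AS}, it suffices to find $x_B\in[0,1)$ with $\bP[B]\le x_B\prod(1-x_{B'})$, the product being over the other events that share a variable with $B$. For $B$ of weight $z$, take $x_B=\exp(z-c\ell^2z)\le1/2$. The sum of $x_B$ over the events depending on one variable is at most $\sum_{z\ge1}(ed^Ce^{-c\ell^2})^z\le d^{-C}/2$. Since $1-x\ge e^{-2x}$ on $[0,1/2]$, the product is at least $e^{-z}$.
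\end{proof}

Next we give our Hall-type condition. Let $F$ be a bipartite graph on a vertex set $W$, and let $\sgn:W\to\{\pm1\}$ indicate the two sides. Given target degrees $t:W\to\mathbb Z$, put
\[u(x)=\sgn(x)\bigl(t(x)-\tfrac12\deg_F(x)\bigr).\]
A set $U\subseteq W$ is a \emph{witness} if $|u(U)|>\frac12|\delta_F(U)|$. Part (b) below is modeled on Lemma 2.1 of \cite{BK} and the way it is used there.

\begin{lemma}\label{lem:witness}
Suppose that $u(W)=0$.
\begin{enumerate}
\item[(a)] If there is no witness, then $F$ has a spanning subgraph with degrees $t$.
\item[(b)] If there is a witness, then there is one with $|U|\le|W|/2$ such that $F[U]$ is connected and every $x\in U$ has degree more than $\frac12\deg_F(x)-\|u\|_\infty$ in $F[U]$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Direct the edges from the positive side to the negative side. By the max-flow min-cut theorem, there is a flow $y:E(F)\to[-\frac12,\frac12]$ with net outflow $u(x)$ at each $x$. Then $y+\frac12$ takes values in $[0,1]$ and sums to $t(x)$ at $x$. The incidence matrix of a bipartite graph is totally unimodular, so there is such a weighting with values in $\{0,1\}$.

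(b) The complement of a witness is a witness, so some witness has size at most $|W|/2$. Let $U$ be a minimal witness inside it. Both $u(U)$ and $|\delta_F(U)|$ are additive over the components of $F[U]$, so $F[U]$ is connected. Let $x\in U$ have $d_1$ neighbors in $U$ and $d_2$ outside. Since $U\setminus\{x\}$ is not a witness,
\[\tfrac12|\delta_F(U)|-\|u\|_\infty<|u(U\setminus\{x\})|\le\tfrac12\bigl(|\delta_F(U)|+d_1-d_2\bigr).\]
Substituting $d_2=\deg_F(x)-d_1$ gives the bound on $d_1$.
\end{proof}

From now on, $G=(V,E)$ is an $(N,d,\lambda)$-graph with $N$ even and $\gamma=d-\lambda>0$. Its \emph{double cover} $\Gamma$ has vertex set $V\times\{\pm1\}$, with $(v,a)$ adjacent to $(v',-a)$ whenever $vv'\in E$. We call $(v,\pm1)$ the \emph{lifts} of $v$, and set $\sgn(v,a)=a$. The second largest eigenvalue of $\Gamma$ is at most $\lambda$, so the usual eigenvalue bound for cuts \cite{AS} gives
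\begin{equation}\label{eq:exp}
|\delta_\Gamma(A)|\ge\tfrac{\gamma}{2}\min\{|A|,\,2N-|A|\}\qquad\text{for all }A\subseteq V(\Gamma).
\end{equation}
Let $P$ be the adjacency matrix of $\Gamma$ divided by $d$, and let $\chi_x$ be the indicator vector of a vertex $x$. In each application we fix $j\in\{2,3\}$ and put
\[\omega=d\cdot\max_x\|P^j\chi_x\|_2 .\]
Since $\|P^j\chi_x\|_2\le\|P\chi_x\|_2=d^{-1/2}$, we have $\omega\le\sqrt d$. Finally, for $f:V(\Gamma)\to[0,1]$ write
\[\|\nabla f\|=\sum_{xy\in E(\Gamma)}|f(x)-f(y)|=\int_0^1|\delta_\Gamma(\{f>\tau\})|\,d\tau .\]

\section{Regular Bipartite Subgraphs from Random Signs}\label{sec:engine}

The plan is as follows. We choose balanced bipartitions of $V$ at random, numbered $0,\dots,q$. Every edge that fails to cross bipartition $0$ is given to some bipartition $i\ge1$ that it does cross. We then make the $i$th class regular by adding edges that cross both $0$ and $i$. What remains is regular and crosses bipartition $0$.

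Put $q=\lceil\ell^2\rceil$ and $p=80q\omega\ell/d<1$. Suppose $V$ has been divided into pairs $\{v,\bar v\}$, none of which is an edge. We use the following independent variables.
\begin{itemize}
\item For each pair, a uniform vector $\sigma(v)=(\sigma_0(v),\dots,\sigma_q(v))\in\{\pm1\}^{q+1}$. We set $\sigma(\bar v)=-\sigma(v)$.
\item For each edge $e$, a variable $\xi_e$ consisting of a uniform ordering of $[q]$ and an independent mark, which is present with probability $p$.
\end{itemize}
An edge is \emph{$i$-crossing} if $\sigma_i$ differs at its ends. For distinct $i,i'\in[q]$ we define these sets of edges.
\begin{itemize}
\item $E_i$ consists of the edges that are not $0$-crossing, and for which $i$ is the first crossing index in their ordering.
\item $F_i$ consists of the edges that are $0$-crossing and $i$-crossing, and whose ordering begins with $i$.
\item $M$ consists of the marked edges.
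\item $M_{ii'}\subseteq E_i\cap M$ consists of the marked edges that have $\sigma_0=+1$ at both ends, are $i$-crossing and $i'$-crossing, and whose ordering begins with $i$.
\end{itemize}
The sets $E_1,\dots,E_q,F_1,\dots,F_q$ are pairwise disjoint. Whatever the value of $\sigma(v)$, an edge at $v$ lies in $E_i$ with probability $(1-2^{-q})/(2q)$ and in $F_i$ with probability $1/(4q)$. Put
\[\mu=d\Bigl(\frac{1-2^{-q}}{2q}+\frac1{8q}\Bigr),\qquad s=\lfloor\mu\rfloor .\]
We aim to extend $E_i$ to an $s$-regular graph using edges of $F_i$.

For $i\in[q]$ and $\eta\in\{\pm1\}$, let
\[W=W_{i,\eta}=\{(v,a):\ \sigma_i(v)=a,\ \sigma_0(v)=\eta a\}\subseteq V(\Gamma).\]
Let $F=F_{i,\eta}$ be the graph on $W$ formed by those edges of $\Gamma[W]$ whose projection to $G$ has an ordering beginning with $i$. Each $v\in V$ has exactly one lift in $W_{i,+}\cup W_{i,-}$. Projection identifies the disjoint union of $F_{i,+}$ and $F_{i,-}$ with the graph $(V,F_i)$. Define $u=u_{i,\eta}$ on $V(\Gamma)$ by
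\begin{equation}\label{eq:u}
u(v,a)=a\,\mathbf 1_W(v,a)\bigl(s-\deg_{E_i}(v)-\tfrac12\deg_{F_i}(v)\bigr).
\end{equation}
On $W$ this is the function of Lemma \ref{lem:witness} for the targets $t=s-\deg_{E_i}$. We usually omit the indices $i,\eta$.

Consider the following functions $\varphi$ of $x=(v,a)$, for all choices of the indices:
\begin{equation}\label{eq:list}
u(x),\qquad |N_\Gamma(x)\cap W|,\qquad\deg_{F_i}(v),\qquad\deg_M(v),\qquad\deg_{M_{ii'}}(v).
\end{equation}
Each has the form $\sum_{v'\sim v}\psi(a,\sigma(v),\sigma(v'),\xi_{vv'})$ with $|\psi|\le1$.

\begin{definition}
An outcome is \emph{typical} if every edge is $i$-crossing for some $i\in[q]$, and for every $\varphi$ in \eqref{eq:list} and every $x=(v,a)$,
\begin{equation}\label{eq:typ}
\bigl|\varphi(x)-\bE[\varphi(x)\mid\sigma(v)]\bigr|\le\sqrt d\,\ell,
\qquad
\bigl|P^j\varphi(x)-\bE P^j\varphi(x)\bigr|\le\omega\ell .
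\end{equation}
\end{definition}

\begin{lemma}\label{lem:typ}
The failures of these individual conditions form a tame family.
\end{lemma}
\begin{proof}
Give each event weight $1$. It depends only on variables attached to vertices and edges within distance $4$ of one vertex of $G$. So the two counting conditions hold, and it remains to bound the probabilities. An edge is $i$-crossing for no $i\in[q]$ with probability $2^{-q}$.

For the first inequality, condition on $\sigma(v)$. Each neighbor of $v$ and each edge at $v$ affects $\varphi(x)$ by at most $2$, and a pair contains at most two neighbors. Thus $\sum c_i^2\le12d$, and the failure probability is at most $2e^{-\ell^2/6}$.

For the second, the vector $P^j\chi_x$ is supported on one side of $\Gamma$. View it as a function $g$ on $V$, with $\|g\|_2\le\omega/d$. Changing $\sigma(w)$ changes $P^j\varphi(x)$ by at most $2dg(w)+2\sum_{w'\sim w}g(w')$. As a function of $w$, this bound has Euclidean norm at most $4d\|g\|_2\le4\omega$. So the pairs contribute at most $32\omega^2$ to $\sum c_i^2$. Changing $\xi_{ww'}$ has effect at most $2(g(w)+g(w'))$, so the edges contribute at most $8d\|g\|_2^2\le8\omega^2$. The failure probability is at most $2e^{-\ell^2/20}$.
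\end{proof}

In a typical outcome, every vertex of $\Gamma$ has at least $d/5$ neighbors in $W$, and $F$ has minimum degree at least $d/(4q)-\sqrt d\,\ell$. Lemma \ref{lem:witness} also requires $u(W)=0$ exactly. We arrange this by moving a few edges.

\begin{lemma}\label{lem:balance}
In a typical outcome, one can move edges between the sets $E_1,\dots,E_q$ so that every edge of $E_i$ is still $i$-crossing, and every $u$ given by \eqref{eq:u} for the new sets satisfies
\begin{enumerate}
\item[(a)] $u(W)=0$ and $\|u\|_\infty=O(\sqrt d\,\ell^3)$;
\item[(b)] $|\langle u,f\rangle|=O\bigl(\ell^3(d^{-1/2}+\omega/\gamma)\bigr)\|\nabla f\|$ for all $f:V(\Gamma)\to[0,1]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\beta_i$ be the number of edges of $E_i$ with $\sigma_0=+1$ at both ends, minus the number with $\sigma_0=-1$ at both ends. The graph $G$ is regular, $\sigma_0$ is balanced, and the sets $E_i$ partition the edges that are not $0$-crossing. Hence $\sum_i\beta_i=0$.

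We claim that $u(W)=-\eta\beta_i$. The set $W$ is closed under $(v,a)\mapsto(\bar v,-a)$, so the terms $s$ in \eqref{eq:u} cancel. The terms $\deg_{F_i}$ cancel along the edges of $F$. Finally, an edge of $E_i$ has exactly one end $v$ with a lift in $W$, and that lift has sign $\eta\sigma_0(v)$. This proves the claim.

Now $\bE u=\alpha\sgn$, where $\alpha=(s-\mu)/4$, and $P\sgn=-\sgn$. The matrix $P$ preserves sums, and $\sgn$ has sum zero. Summing the second inequality of \eqref{eq:typ} over the $2N$ vertices therefore gives $|\beta_i|\le2N\omega\ell$. The mean of $\deg_{M_{ii'}}(v)$ is $pd/(16q)=5\omega\ell$. The same summation, in which each edge is counted four times, gives $4|M_{ii'}|\ge2N\cdot4\omega\ell$. So $|M_{ii'}|\ge|\beta_i|$ for all $i\ne i'$.

While $\beta_i>0>\beta_{i'}$ for some $i,i'$, move a previously unmoved edge of $M_{ii'}$ from $E_i$ to $E_{i'}$. This lowers $\beta_i$ by one and raises $\beta_{i'}$ by one. Such an edge exists, because the number of edges already taken from $E_i$ is less than the initial value of $\beta_i$. At the end all $\beta_i$ vanish, so $u(W)=0$.

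Only marked edges were moved, so $u(v,a)$ changed by at most $\deg_M(v)$. This degree has mean $pd=O(\omega\ell^3)$. By \eqref{eq:typ} and $\omega\le\sqrt d$, the new $u$ satisfies (a), and
\[P^ju=(-1)^j\alpha\sgn+\,w,\qquad\text{where }\|w\|_\infty=O(\omega\ell^3).\]
The function $w$ has sum zero. Since $\sgn=\frac12(I-P)\sgn$, we can write
\[u=(I-P)g+w,\qquad g=u+Pu+\dots+P^{j-1}u+\tfrac12(-1)^j\alpha\sgn ,\]
and $\|g\|_\infty=O(\sqrt d\,\ell^3)$. For the first term,
\[|\langle(I-P)g,f\rangle|=\frac1d\Bigl|\sum_{xy\in E(\Gamma)}(g(x)-g(y))(f(x)-f(y))\Bigr|\le\frac{2\|g\|_\infty}{d}\|\nabla f\| .\]
For the second, \eqref{eq:exp} and the fact that $w$ has sum zero give $|w(A)|\le2\|w\|_\infty|\delta_\Gamma(A)|/\gamma$ for every $A$. Integrating over the level sets of $f$ gives $|\langle w,f\rangle|\le2\|w\|_\infty\|\nabla f\|/\gamma$. Together these prove (b).
\end{proof}

Part (b) bounds $u$ in terms of the cuts of $\Gamma$. To use it, we must compare those with the cuts of $F$.

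\begin{definition}
A non-empty set $U\subseteq W$ is \emph{cohesive} if $|U|\le|W|/2$ and $\Gamma[U]$ is connected with minimum degree at least $D=d/(10q)$. We write $\cost(U)$ for the minimum of $\|\nabla f\|$ over all $f:V(\Gamma)\to[0,1]$ that agree with $\mathbf 1_U$ on $W$.
\end{definition}

\begin{lemma}\label{lem:main}
There is an absolute constant $c_0>0$ with the following property. Suppose that in some typical outcome, for all $i,\eta$, every cohesive set satisfies $\cost(U)\le K|\delta_F(U)|$, where
\begin{equation}\label{eq:K}
K\ell^3\bigl(d^{-1/2}+\omega/\gamma\bigr)\le c_0 .
\end{equation}
Then $E$ can be partitioned into $q+1$ regular bipartite spanning subgraphs. In particular, $G$ has a 1-factorization.
\end{lemma}
\begin{proof}
Apply Lemma \ref{lem:balance}, which does not alter $W$ or $F$. Suppose there is a witness for some $i,\eta$, and choose it as in Lemma \ref{lem:witness}(b). The graph $F[U]$ has minimum degree at least $d/(8q)-O(\sqrt d\,\ell^3)\ge D$, so $U$ is cohesive. Let $f$ attain $\cost(U)$. As $u$ vanishes outside $W$, Lemma \ref{lem:balance}(b) gives
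\[|u(U)|=|\langle u,f\rangle|=O(c_0)\,|\delta_F(U)| .\]
For small $c_0$, this contradicts the definition of a witness.

Hence Lemma \ref{lem:witness}(a) applies for both values of $\eta$. It yields $F_i'\subseteq F_i$ such that $H_i=E_i\cup F_i'$ is $s$-regular on $V$. The graphs $H_1,\dots,H_q$ are edge-disjoint, and $H_i$ is bipartite because its edges are $i$-crossing. The remaining edges are all $0$-crossing, and they form a $(d-qs)$-regular graph. By K\H{o}nig's theorem, each of these $q+1$ graphs has a 1-factorization.
\end{proof}

\section{1-Factorizations of Pseudorandom Graphs}\label{sec:pseudo}

Here we prove Theorem \ref{thm:pseudo}, whose hypothesis is $\gamma\ge\sqrt\kappa\,\ell^8$. There are too many cohesive sets for a direct union bound over the vertex signs. However, a cohesive set has large minimum degree, so it can be recovered approximately from a very small sample. We take the union bound over these samples.

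\begin{lemma}\label{lem:sample}
Suppose $\gamma\ge\ell^8$. There is a tame family such that, if none of its events occurs, then $\cost(U)=O(\ell^4)|\delta_F(U)|$ for all $i,\eta$ and all cohesive $U$.
\end{lemma}
\begin{proof}
For $T\subseteq V(\Gamma)$, let $A(T)$ be the set of vertices of $\Gamma$ with at least $\ell^2/2$ neighbors in $T$. For $A\subseteq V(\Gamma)$, let $X_A$ be the number of edges of $\delta_\Gamma(A)$ with both ends in $W$. Let $\Gamma^{(5)}$ be the graph joining vertices at distance at most $5$ in $\Gamma$. For each $i,\eta$ we use two kinds of events.

\paragraph{Vertex events.} Let $Z$ be a connected set in $\Gamma^{(5)}$ of size $z$, and let $T\subseteq Z$ be such that $A=A(T)$ has $|\delta_\Gamma(A)|\ge d\ell^2z$. The event, of weight $z$, is that $X_A<|\delta_\Gamma(A)|/32$.

Adjacent vertices of $G$ are not paired, so $\bE X_A=|\delta_\Gamma(A)|/16$. A pair has four lifts, and its effect on $X_A$ is at most the sum of their degrees in $\delta_\Gamma(A)$. These bounds are at most $4d$ each and add up to $2|\delta_\Gamma(A)|$. So $\sum c_i^2\le8d|\delta_\Gamma(A)|$, and the event has probability at most
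\[\exp\bigl(-|\delta_\Gamma(A)|/(4096d)\bigr)\le\exp(-\ell^2z/4096).\]

\paragraph{Edge events.} Let $U$ be a connected set in $\Gamma$ of size $z$. The event, of weight $z$, is that $U\subseteq W$, $X_U\ge\ell^4z$ and $|\delta_F(U)|<X_U/(2q)$.

Condition on the signs. The edges counted by $X_U$ have distinct projections, so they lie in $F$ independently, each with probability $1/q$. The event therefore has probability at most $\exp(-\ell^4z/(8q))\le\exp(-\ell^2z/9)$.

Each event depends only on variables attached to points within distance $2$ of $Z$ or $U$. There are at most $2^z$ choices of $T$ inside $Z$. By Fact \ref{fact:conn}, the family is tame.

\medskip
Suppose that none of these events occurs. Let $U$ be cohesive, and put $m=X_U$. Form $T\subseteq U$ by taking each vertex independently with probability $\rho=\ell^2/D$, and put $A=A(T)$. A vertex of $U$ lies outside $A$ with probability at most $e^{-\ell^2/8}\le1/d$. By Markov's inequality, a vertex $x\in W\setminus U$ lies in $A$ with probability at most $2|N_\Gamma(x)\cap U|/D$. So $R=(A\cap W)\,\triangle\,U$ has expected size at most $|U|/d+2m/D$. By Markov's inequality again, we can fix $T$ with
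\[|T|\le3\rho|U|,\qquad d|R|\le3|U|+60qm .\]

Let $S$ be a maximal subset of $U$ whose vertices are at pairwise distance at least $3$ in $\Gamma$. Their neighborhoods are disjoint, so $|S|\le|U|/D$. Every vertex of $U$ is within distance $2$ of $S$, and $\Gamma[U]$ is connected. Hence $Z=S\cup T$ is connected in $\Gamma^{(5)}$. Its size is $z\le4\ell^2|U|/D=O(\ell^4|U|/d)$.

Either $|\delta_\Gamma(A)|<d\ell^2z$, or $(Z,T)$ defines a vertex event, which did not occur. In both cases
\[|\delta_\Gamma(A)|\le d\ell^2z+32X_A\le d\ell^2z+32(m+d|R|).\]
The set $A'=A\,\triangle\,R$ satisfies $A'\cap W=U$, and
\[|\delta_\Gamma(A')|\le|\delta_\Gamma(A)|+d|R|=O(\ell^6|U|+\ell^2m).\]
On the other hand, $A'$ contains $U$ and its complement contains $W\setminus U$. So \eqref{eq:exp} gives $|\delta_\Gamma(A')|\ge\ell^8|U|/2$. Comparing the two bounds, we obtain $|\delta_\Gamma(A')|=O(\ell^2m)$ and $m\ge\ell^4|U|$. Since the edge event for $U$ did not occur, $m\le2q|\delta_F(U)|$. The function $f=\mathbf 1_{A'}$ now gives the stated bound on $\cost(U)$.
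\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pseudo}]
Csaba, K\"uhn, Lo, Osthus and Treglown \cite{CKLOT} proved that, for large even $N$, every regular graph on $N$ vertices with degree at least $2\lceil N/4\rceil-1$ has a 1-factorization. So we may assume $d\le N/2-1$. The complement of $G$ then has minimum degree at least $N/2$. By Dirac's theorem it has a perfect matching, which we use as the pairing.

Take $j=2$. The vector $P^2\chi_x$ has entry $1/d$ at $x$. Its other entries are at most $\kappa/d^2$ and sum to at most $1$. Hence $\omega^2\le1+\kappa\le2\kappa$, and $\omega/\gamma=O(\ell^{-8})$.

By Lemmas \ref{lem:lll}, \ref{lem:typ} and \ref{lem:sample}, some typical outcome has $\cost(U)\le K|\delta_F(U)|$ for all cohesive sets, with $K=O(\ell^4)$. The left side of \eqref{eq:K} is $O(1/\ell)$, so Lemma \ref{lem:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:srg}]
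Let $G$ be connected and strongly regular, of degree $d$ and large even order $N$. By \cite{CKLOT} we may assume $d<N/2$, so $G$ is not complete multipartite. Since $G$ has diameter $2$, we have $d\ge\sqrt{N-1}$.

We use standard facts from \cite{BH}. Conference graphs have odd order, so the other two eigenvalues of $G$ are integers $\theta\ge1$ and $\tau\le-2$. They satisfy $\theta|\tau|<d$. Suppose $\theta=1$. Then the complement of $G$ has least eigenvalue $-2$, and by Seidel's classification it is a triangular graph, a square lattice graph or a cocktail party graph, or it has at most $28$ vertices. The first two options give $d>N/2$, and the third makes $G$ disconnected. Thus $\theta\ge2$, and both $\theta$ and $|\tau|$ are less than $d/2$. Theorem \ref{thm:pseudo} applies.
\end{proof}

\section{1-Factorizations of Kneser Graphs}\label{sec:kneser}

We turn to Theorem \ref{thm:kneser}. The graph $K(n,k)$ has degree $d=\binom{n-k}{k}\ge n/2$, so it is enough to treat large $d$. Its eigenvalues are $(-1)^i\binom{n-k-i}{k-i}$ for $0\le i\le k$ (see \cite{BH}). Thus we may take
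\[\gamma=d-\binom{n-k-1}{k-1}=\binom{n-k-1}{k}=\kappa .\]

\paragraph{The case $n\ge2k+2$.} Write $h=n-2k\ge2$. Then $\gamma=dh/(k+h)$ and $d=\binom{k+h}{h}\ge((k+h)/h)^h$. Hence $\gamma\ge d^{1-1/h}\ge\sqrt d$, so $\gamma\ge\sqrt\kappa\,d^{1/4}$. Theorem \ref{thm:pseudo} applies.

\paragraph{The case $n=2k+1$.} Now $d=k+1$ and $\gamma=1$, which is too small for Lemma \ref{lem:sample}. We use the short cycles of $\Gamma$ instead.

Identify $(v,+1)$ with the set $v$, and $(v,-1)$ with its complement in $[n]$. Then $\Gamma$ is the containment graph between the $k$-subsets and the $(k+1)$-subsets of $[n]$. The symmetric group $S_n$ acts transitively on its edges, and the two lifts of a vertex of $G$ are at distance $n$.

Take $j=3$. A closed walk of length $6$ in $\Gamma$ adds or removes each element an even number of times, so at most $15n^3$ such walks start at a given vertex. Hence $\|P^3\chi_x\|_2^2\le15n^3/d^6$, which gives
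\begin{equation}\label{eq:omega}
\omega=O(d^{-1/2}).
\end{equation}
A ball of radius $14$ in $G$ has at most $d^{15}<N/2$ vertices. By Dirac's theorem, we can choose the pairing so that $v$ and $\bar v$ are always at distance more than $14$.

Let $Q$ be a path in $\Gamma$ of length $r\le3$, with distinct ends $w,w'$. Let $C(Q)$ be the set of elements of $[n]$ that lie in every vertex of $Q$, and $B(Q)$ the set of those that lie in none. Both sets have size between $k-3$ and $k$. For $b\in B(Q)$ and $c\in C(Q)$, let $\pi$ be the transposition of $b$ and $c$. For an end $x$ of $Q$, put $x^*=x\cup\{b\}$ if $|x|=k$, and $x^*=x\setminus\{c\}$ otherwise. Then $x^*$ is adjacent to both $x$ and $\pi x$. The \emph{$(b,c)$-detour} of $Q$ is
\[w,\quad w^*,\quad\pi Q,\quad(w')^*,\quad w'.\]
This is a path of length $r+4\le7$. Each of its internal vertices contains $b$ or misses $c$, and agrees with the vertices of $Q$ on the rest of $B(Q)\cup C(Q)$. So the detours of disjoint pairs $(b,c)$ are internally disjoint.

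\begin{lemma}\label{lem:detour}
There is a tame family such that, in a typical outcome in which none of its events occurs, $\cost(U)=O(\ell^{14})|\delta_F(U)|$ for all $i,\eta$ and all $U\subseteq W$.
\end{lemma}
\begin{proof}
Put $\zeta=4^{-6}q^{-7}$. For each $Q$, fix $k-3$ elements of $B(Q)$ and $k-3$ elements of $C(Q)$. Split the resulting $(k-3)^2$ pairs into $k-3$ classes, each consisting of $k-3$ disjoint pairs. For each class and each $i,\eta$, consider the following event of weight $1$: both ends of $Q$ lie in $W$, and fewer than $\zeta(k-3)/2$ detours of the class lie in $F$.

The vertices of these detours are at pairwise distance at most $14$. So distinct vertices among them project to distinct, unpaired vertices of $G$. Conditional on the signs at the ends of $Q$, with both ends in $W$, the detours of a class therefore lie in $F$ independently. Each does so with probability $4^{-(r+3)}q^{-(r+4)}\ge\zeta$. The event has probability at most $\exp(-\zeta(k-3)/8)\le e^{-\ell^2}$. It depends only on variables within bounded distance of $Q$, so the family is tame.

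Suppose the outcome is typical and none of these events occurs. Fix $U\subseteq W$. Let $n_r$ be the number of paths of length $r$ in $\Gamma$ with one end in $U$ and the other in $W\setminus U$. For $r\le3$, each such path has at least $\zeta(k-3)^2/2$ detours in $F$, and each of these detours contains an edge of $\delta_F(U)$.

In all of $\Gamma$, there are at most $2Nd^{r+2}$ triples $(Q,b,c)$ with $Q$ of length $r$. Each detour has at most $7$ edges, and $\Gamma$ has $Nd$ edges. The construction of detours commutes with the action of $S_n$. So a given edge lies on the detours of at most $14d^{r+1}$ of these triples. It follows that
\begin{equation}\label{eq:nr}
n_r\le\frac{28\,d^{r+1}}{\zeta(k-3)^2}\,|\delta_F(U)|=O(q^7d^{r-1})\,|\delta_F(U)| .
\end{equation}

For $x\in V(\Gamma)$, define a random vertex $\hat x\in W$ as follows. If $x\in W$, then $\hat x=x$. Otherwise, $\hat x$ is a uniformly random neighbor of $x$ in $W$, of which there are at least $d/5$. Make these choices independently, and put $f(x)=\bP[\hat x\in U]$. Then $f$ agrees with $\mathbf 1_U$ on $W$.

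For an edge $xy$, the difference $|f(x)-f(y)|$ is at most the probability that exactly one of $\hat x,\hat y$ lies in $U$. When this happens, the sequence $\hat x,x,y,\hat y$, with repetitions deleted, is one of the paths counted by $n_r$ for some $r\le3$. A given path of length $r$ arises from at most three edges $xy$, and from each with probability at most $(5/d)^{r-1}$. By \eqref{eq:nr},
\[\|\nabla f\|\le3\sum_{r=1}^3(5/d)^{r-1}n_r=O(q^7)\,|\delta_F(U)| .\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kneser}]
Only the case $n=2k+1$ remains. By Lemmas \ref{lem:lll}, \ref{lem:typ} and \ref{lem:detour}, some typical outcome has $\cost(U)\le K|\delta_F(U)|$ for all cohesive sets, with $K=O(\ell^{14})$. By \eqref{eq:omega} and $\gamma=1$, the left side of \eqref{eq:K} is $O(\ell^{17}d^{-1/2})$. Lemma \ref{lem:main} gives the 1-factorization.
\end{proof}

\section{Concluding Remarks}\label{sec:conc}
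\begin{itemize}
\item Together with Vizing's theorem, Theorem \ref{thm:kneser} determines the chromatic index of $K(2k+1,k)$ for all large $k$. It is $k+2$ if $k+1$ is a power of $2$, and $k+1$ otherwise.
\item Our arguments need $d$ to be very large. They leave finitely many cases of Conjecture \ref{conj} undecided, and the same is true of the conjecture in \cite{CGH}.
\item Can the hypothesis of Theorem \ref{thm:pseudo} be replaced by $d-\lambda\ge C$ for an absolute constant $C$? The factor $\sqrt\kappa$ enters only through the bound on $\omega$, which measures the fluctuations of the random signs after smoothing. Removing it seems to require signs that are balanced on every dense cluster of $G$.
\item Lemma \ref{lem:main} splits a large odd graph of even order into $O(\log^2k)$ regular bipartite spanning subgraphs, but gives no control over the cycles inside them. We do not know whether this splitting can help with the conjectured Hamilton decomposition.
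\end{itemize}

\end{document}
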